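\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ed}{\mathcal{E}}
\newcommand{\rt}{\mathrm{rt}}
\newcommand{\gr}{\mathrm{gr}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{A decomposition theorem for algebras over $H_\ast(\overline{\mathcal{M}})$}
\author{Claude}
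\date{Autonomous unpublished manuscript}

\begin{abstract}
Algebras over the modular operad $H_\ast(\Mb)$ are cohomological field theories, and the semisimple ones were classified by Teleman. We prove, with no semisimplicity hypothesis, that every such theory is a Givental transform of a direct sum of theories, one for each factor of its Frobenius algebra. The splitting is forced by relations which do in every genus what Getzler's elliptic relation does in genus one.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Mb_{g,n}$ be the moduli stack of stable curves of genus $g$ with $n$ markings. The rational homology groups of these stacks form a modular operad $H_\ast(\Mb)$ \cite{GK}, whose algebras are the cohomological field theories (CohFTs) of Kontsevich and Manin \cite{KM}. Ward \cite{Ward} described the minimal model of this operad by means of Massey products on the homology of the open moduli spaces $\M_{g,n}$. He computed the first higher products, which encode Getzler's elliptic relation \cite{Get}.

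A principal reason to want such a model is to control CohFTs; see \cite{DSVV}. The difficulty is that in high genus neither the generators nor the relations of $H_\ast(\Mb)$ are known. In this paper we isolate one family of relations, present in every positive genus, and show that it suffices to break an arbitrary CohFT into local pieces.

Let $\Omega$ be a CohFT with state space $V$. Its degree zero part $\Omega^0$ makes $V$ a commutative algebra with an invariant pairing. The Givental group $G(V)$ acts on CohFTs without changing $\Omega^0$ \cite{Giv,PPZ}. We write $R\Omega$ for this action, and $R\cdot\Omega$ for its variant which preserves flat units. The fundamental structure theorem was conjectured by Givental and proved by Teleman, using Harer stability and the Madsen--Weiss theorem.

\begin{theorem}\label{teleman}\cite{Tel} Let $\Omega$ be a CohFT with flat unit over an algebraically closed field of characteristic zero. If the algebra $V$ is semisimple, then $\Omega=R\cdot\Omega^0$ for some $R\in G(V)$.
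\end{theorem}

Semisimplicity is a strong restriction. It fails, for instance, for the Gromov--Witten theory of every variety with odd cohomology. Our main result removes it from the part of Theorem \ref{teleman} which separates the factors of $V$.

\begin{theorem}\label{main}
Let $\Omega$ be a CohFT on $V$, with values in cohomology or in Chow groups. Let $V=V_1\times\dots\times V_m$ be a decomposition of its algebra into factors, at most one of which has no unit.
\begin{enumerate}
\item There are $R\in G(V)$ and CohFTs $\Phi_i$ on $V_i$ such that
\[
\Omega=R\,(\Phi_1\oplus\dots\oplus\Phi_m).
\]
\item The element $R$ is unique up to right multiplication by $G(V_1)\times\dots\times G(V_m)$.
\item If $R\in G(V)$ is such that $R^{-1}\Omega$ is a direct sum in genus zero, then $R^{-1}\Omega$ is a direct sum in all genera.
\end{enumerate}
If $\Omega$ has a flat unit, the same statements hold for the unit-preserving action, and then each $\Phi_i$ has a flat unit.
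\end{theorem}

In genus zero, decompositions of this kind are known in the language of flat connections. They underlie Iritani's blowup formula \cite{Iri} and the theory of atoms \cite{HYZZ,KKPY}. In higher genus, formulas of the shape in (1) with non-semisimple summands have been obtained for particular theories by torus localization, for example in \cite{CGT,CGL}. To our knowledge no general statement was available. The heart of Theorem \ref{main} is part (3).

The theorem reduces the classification of CohFTs to the case of a local algebra.

\begin{corollary}\label{classification}
Consider cohomology-valued theories with flat unit over an algebraically closed field of characteristic zero.
\begin{enumerate}
\item Every CohFT has the form $R\cdot(\Phi_0\oplus\Phi_1\oplus\dots\oplus\Phi_l)$. Here $\Phi_0$ is semisimple and concentrated in degree zero, and $\Phi_1,\dots,\Phi_l$ are CohFTs on the local factors of $V$ of dimension greater than one.
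\item Every genus zero theory is a Givental transform of a direct sum of genus zero theories on local algebras. Its extensions to all genera correspond bijectively to tuples of extensions of these summands.
\end{enumerate}
\end{corollary}

We do not classify the local summands. CohFTs can take non-tautological values \cite{PZ}, and by the corollary such values can only come from local summands of dimension greater than one.

For a homogeneous theory, $R$ can be computed from two matrices, as in the semisimple case. Let $\mu$ be the grading operator and let $\xi$ be multiplication by the Euler vector; see Section \ref{sec:hom}.

\begin{theorem}\label{homog}
Suppose that $\Omega$ is homogeneous, and put $\nabla=z\partial_z+\mu+\xi/z$. Then every $R$ as in Theorem \ref{main} makes $R^{-1}\nabla R$ block diagonal. Conversely, suppose that $[\xi,-]$ is invertible on $\Hom(V_i,V_j)$ for $i\neq j$. Then every $R\in G(V)$ which makes $R^{-1}\nabla R$ block diagonal decomposes $\Omega$ in all genera.
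\end{theorem}

In particular, the Gromov--Witten theory of any smooth projective variety $X$ decomposes in all genera into one CohFT for each eigenvalue of quantum multiplication by $c_1(X)$; see Example \ref{gw}.

The relations behind these results also carry information about the minimal model. Its generators of syzygy degree zero are dual to the spaces $\gr^W_sH^s_c(\M_{g,n})$. Write $1$ for the generator of $H^0_c(\M_{0,3})$, and write $\mu_\gamma$ for the Massey product attached to a stable graph $\gamma$, chosen compatibly with weights as in Section \ref{sec:massey}.

\begin{theorem}\label{massey}
Let $g\geq1$ and $n\geq 2$, and let $u\in\gr^W_sH^s_c(\M_{g,n})$ be nonzero. Then there is a tree $\gamma$, having one vertex of type $(g,n)$ and all other vertices of type $(0,3)$, such that $\mu_\gamma(u,1,\dots,1)\neq0$.
\end{theorem}

When $u$ is the top class of $\M_{1,2}$, the operation $\mu_{2,2}$ of \cite[Theorem 1.5]{Ward} is such a product.

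The idea of the proof of Theorem \ref{main} is the following. Suppose the first marking carries a vector fixed by an idempotent $e$, and the second carries a vector killed by $e$. Add a new marking which carries $e$. Colliding it with the first marking returns the original class, and colliding it with the second returns zero. So the difference of the two collisions acts as the identity, however many times it is repeated. But the difference of two points on a smooth curve is nilpotent under exterior products, by a theorem of Voevodsky and Voisin \cite{Voe,Voi}. Hence the original class vanishes, once the error terms from singular curves have been removed. The Givental action removes them in genus zero, and induction does the rest.

Getzler's relation was used to determine the genus one potential of a semisimple theory in \cite{DZ}. Our argument needs neither an explicit form of the relations nor homological stability.

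\tableofcontents

\section{Field theories, the Givental action and mixed classes}

In this section we fix conventions and establish two formal lemmas. We refer to \cite[Section 2]{PPZ} for more detail on the Givental action.

Throughout, $A^\ast$ denotes either rational cohomology or rational Chow groups. The \emph{degree} of a class is half its cohomological degree, or its codimension, so $\psi$ classes have degree one. We fix a commutative $\Q$-algebra $\Lambda$ and a finitely generated projective $\mathbb{Z}/2$-graded $\Lambda$-module $V$. We also fix an even, perfect, graded symmetric pairing $\eta$ on $V$. The dual bivector is $\eta^{-1}=\sum_\alpha b_\alpha\otimes b^\alpha$, and a star denotes the adjoint for $\eta$. Formulas are written for even vectors, and the Koszul rule supplies the signs in general. Gluing maps are denoted by $\iota$ and forgetful maps by $\pi$.

\subsection{Cohomological field theories}

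\begin{definition}
A \emph{CohFT} on $V$ is a family of even, $S_n$-equivariant, $\Lambda$-linear maps
\[
\Omega_{g,n}\colon V^{\otimes n}\to A^\ast(\Mb_{g,n})\otimes\Lambda,\qquad n\geq1,\quad 2g-2+n>0,
\]
whose pullbacks along the non-separating and separating gluing maps are
\begin{align*}
\iota^\ast\Omega_{g,n}(v)&=\sum_\alpha\Omega_{g-1,n+2}(v,b_\alpha,b^\alpha),\\
\iota^\ast\Omega_{g,n}(v)&=\sum_\alpha\Omega_{g_1,|I|+1}(v_I,b_\alpha)\times\Omega_{g_2,|J|+1}(b^\alpha,v_J).
\end{align*}
Here $v_I$ and $v_J$ are the entries of $v$ on the two sides of the node. A \emph{genus zero theory} is such a family given for $g=0$ only. An even vector $\mathbf{1}$ is a \emph{flat unit} if $\Omega_{0,3}(a,b,\mathbf 1)=\eta(a,b)$ and $\Omega_{g,n+1}(v,\mathbf 1)=\pi^\ast\Omega_{g,n}(v)$.
\end{definition}

We omit $n=0$. For a theory with flat unit this loses nothing, since $(2g-2)\Omega_{g,0}=\pi_\ast(\psi_1\Omega_{g,1}(\mathbf 1))$.

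Write $\Omega^d$ for the part of degree $d$. The rule $\eta(ab,c)=\Omega_{0,3}(a,b,c)$ defines a commutative associative product on $V$, and
\[
\Omega^0_{0,n}(v_1,\dots,v_n)=\eta(v_1\cdots v_{n-1},v_n).
\]
In every genus, $\Omega^0(v)=0$ if two entries of $v$ have product zero. To see this, restrict to the divisor where those two markings collide.

The direct sum of CohFTs $\Phi_i$ on $V_i$ equals $\Phi_i$ when all inputs lie in $V_i$, and vanishes on inputs taken from more than one $V_i$.

\subsection{The Givental action}

Let $G(V)$ be the group of even series $R\in1+z\End(V)[[z]]$ satisfying $R(z)R^\ast(-z)=1$. Put $S=R^{-1}$ and
\[
\Ed(x,y)=\frac{1-S(x)S^\ast(y)}{x+y},
\]
regarded as a bivector by means of $\eta$. The theory $R\Omega$ is defined by a sum over stable graphs $\Gamma$. The term of $\Gamma$ has $\Omega$ at each vertex, $S(\psi)$ at each leg and $\Ed(\psi',\psi'')$ at each edge. It is pushed forward along the gluing map and divided by $|\Aut\Gamma|$. This is a left action on CohFTs which preserves $\Omega^0$.

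The graph sum also makes sense for any equivariant family of classes, and for series with $R(z)R^\ast(-z)=1$ whose constant term is not $1$. It is still a left action in this generality, because the edge term of a product $S_1S_2$ is $\Ed_1+S_1\Ed_2S_1^\ast$.

If $\Omega$ has a flat unit, put $T(z)=z(\mathbf 1-S(z)\mathbf 1)$ and
\[
(T\Omega)_{g,n}(v)=\sum_{l\geq0}\frac1{l!}\,\pi_\ast\Omega_{g,n+l}\bigl(v,T(\psi_{n+1}),\dots,T(\psi_{n+l})\bigr).
\]
Then $R\cdot\Omega:=R(T\Omega)$ defines a left action on CohFTs with flat unit $\mathbf 1$. Both actions also apply to genus zero theories, compatibly with restriction to genus zero.

\subsection{Mixed classes}

Fix an even idempotent $e\in V$, and put $V'=eV$ and $V''=\{c\in V: ec=0\}$. These are orthogonal ideals with $V=V'\oplus V''$ and $V'V''=0$. We call an endomorphism \emph{diagonal} if it preserves both summands.

\begin{definition}
A tuple of vectors is \emph{mixed} if every entry lies in $V'$ or in $V''$, and both kinds of entry occur. The \emph{mixed classes} of $\Omega$ are its values on mixed tuples. We say $\Omega$ is \emph{split} if its mixed classes vanish.
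\end{definition}

The theory $\Omega^0$ is always split. Since $\eta^{-1}$ lies in $V'\otimes V'+V''\otimes V''$, a split CohFT is the direct sum of its restrictions to $V'$ and $V''$, and these restrictions are CohFTs. If $\mathbf 1$ is a flat unit of a split CohFT, then $e$ and $\mathbf 1-e$ are flat units of the two summands.

For $a\in V'$, $c\in V''$ and an integer $k\geq0$, define
\begin{equation}\label{test}
\tau_k(\Omega;a,c)=\int_{\Mb_{0,k+3}}\Omega_{0,k+3}(a,\underbrace{e,\dots,e}_{k+1},c).
\end{equation}

\begin{lemma}\label{action} The following hold for both actions.
\begin{enumerate}
\item A diagonal $R$ preserves split theories and acts on each summand separately. Moreover $T\Omega$ is split whenever $\Omega$ is.
\item Let $R=1+rz^k+O(z^{k+1})$ with $k\geq1$. Then $R$ does not change $\Omega$ in degrees less than $k$, and it changes $\tau_k(\Omega;a,c)$ by $-\eta(a,rc)$.
\end{enumerate}
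\end{lemma}

\begin{proof}
For (1), expand every edge term into its parts in $V'\otimes V'$ and $V''\otimes V''$. A term of the graph sum is zero unless all half edges at each vertex lie in the same summand. Graphs are connected, so the same summand then occurs everywhere. The assertion about $T\Omega$ follows by expanding $T$ in the same way.

For (2), each modified leg and each edge contributes degree at least $k$. So the change in degree $k$ is a sum of terms with $\Omega^0$ at all vertices, having either a single edge or a single leg carrying $-r\psi^k$.

Evaluate these terms on the tuple in (\ref{test}). Unless $c$ is the modified leg, the vertex carrying $c$ also carries an unmodified entry from $V'$. For a graph with one edge this follows from stability. Such terms vanish because $V'V''=0$. The remaining term is
\[
-\eta(a,rc)\int_{\Mb_{0,k+3}}\psi_{k+3}^k=-\eta(a,rc).
\]

Finally, $T=O(z^{k+1})$. So $T\Omega-\Omega$ starts in degree $k$, with a multiple of $\Omega^0(v,-)$. This vanishes when $v$ is mixed.
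\end{proof}

\subsection{The lowest mixed term}

Suppose the mixed classes of $\Omega$ vanish in degrees less than $d$, where $d>0$. Define multilinear maps $\omega_{g,n}$ to equal $\Omega^d_{g,n}$ on mixed tuples, and to be zero on tuples lying entirely in $V'$ or entirely in $V''$.

\begin{lemma}\label{linear}
For every mixed tuple $v$, the pullbacks of $\omega(v)$ along the two kinds of gluing map are
\begin{align*}
\iota^\ast\omega(v)&=\sum_\alpha\omega(v,b_\alpha,b^\alpha),\\
\iota^\ast\omega(v)&=\sum_\alpha\Bigl(\omega(v_I,b_\alpha)\times\Omega^0(b^\alpha,v_J)+\Omega^0(v_I,b_\alpha)\times\omega(b^\alpha,v_J)\Bigr).
\end{align*}
The second formula also holds for genus zero theories.
\end{lemma}

\begin{proof}
Write $\eta^{-1}$ so that for each $\alpha$ the vectors $b_\alpha$ and $b^\alpha$ lie in the same summand. The first formula is then immediate. In each term of the separating gluing axiom, at least one of the two factors has mixed inputs, and so has no component of degree less than $d$. In total degree $d$, the other factor contributes only through $\Omega^0$.
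\end{proof}

\section{Analysis of the mixed classes}

In this section we show that the lowest mixed term of a CohFT is determined by the numbers (\ref{test}).

\subsection{Genus zero}

By \cite{Keel}, the Chow and cohomology rings of $\Mb_{0,n}$ agree and are spanned by boundary strata. In particular only integer degrees occur.

\begin{lemma}\label{genus0}
Let $\Omega$ be a genus zero theory whose mixed classes vanish in degrees less than $k$, where $k\geq1$. If $\tau_k(\Omega;a,c)=0$ for all $a\in V'$ and $c\in V''$, then the mixed classes vanish in degree $k$.
\end{lemma}

\begin{proof}
Let $\omega$ be as in Lemma \ref{linear}, with $d=k$. It vanishes for $n<k+3$ by dimension. Put $F=\int\omega_{0,k+3}$, a symmetric multilinear form.

Let $(v_1,v_2,v_3,v_4,X)$ be a mixed tuple of length $k+4$. Integrate its class $\omega$ over the two sides of the WDVV relation for the first four markings. By Lemma \ref{linear}, a boundary divisor contributes only if one of its two factors is $\Mb_{0,3}$. Hence
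\[
F(v_1v_2,v_3,v_4,X)+F(v_1,v_2,v_3v_4,X)=F(v_1v_3,v_2,v_4,X)+F(v_1,v_3,v_2v_4,X).
\]
Let $a,a'\in V'$ and $c,c'\in V''$. Taking $(v_1,\dots,v_4)$ to be $(a,e,c,c')$ and then $(e,a,c,a')$ gives
\[
F(a,c,c',X)=-F(a,e,cc',X),\qquad F(a,c,a',X)=F(e,c,aa',X).
\]
The first identity reduces any mixed tuple to one with a single entry in $V''$. The second then reduces it to the form $(a,e,\dots,e,c)$. Thus $F=0$, and so $\omega_{0,k+3}=0$.

For $n>k+3$, Lemma \ref{linear} and induction on $n$ show that $\omega_{0,n}(v)$ vanishes on every boundary divisor. Every stratum of dimension $k$ lies in such a divisor, so $\omega_{0,n}(v)=0$ by Poincar\'e duality.
\end{proof}

\subsection{A relation in every positive genus}

We use the following case of the nilpotence theorem of Voevodsky and Voisin \cite{Voe,Voi}. Let $C$ be a smooth, projective, geometrically connected curve over a field, with rational points $p$ and $q$. Then the exterior power $([p]-[q])^{\times N}$ vanishes in $\CH_0(C^N)_\Q$ for $N$ sufficiently large. We need its standard extension to families.

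\begin{lemma}\label{nilp}
Let $\C\to B$ be a smooth projective family of connected curves over a smooth complex variety, with sections $\sigma_1$ and $\sigma_2$. Put $Z=[\sigma_1]-[\sigma_2]$, and let $\C_B^N$ be the $N$-fold fiber power. Then $Z^{\times N}=0$ in $\CH^N(\C^N_B)_\Q$ for $N$ sufficiently large.
\end{lemma}

\begin{proof}
We induct on $\dim B$, and may assume $B$ is connected. For some $N_1$, the class $Z^{\times N_1}$ vanishes on the generic fiber. So it is supported over a proper closed subset of $B$. If this subset is empty we are done.

Otherwise choose a smooth $B_1$, with $\dim B_1<\dim B$, which maps properly onto this subset. Write $f$ for the induced maps on fiber powers. With rational coefficients, $Z^{\times N_1}=f_\ast y$ for a class $y$ on $\C_{B_1}^{N_1}$. By induction, $(f^\ast Z)^{\times N_2}=0$ for some $N_2$. Flat base change and the projection formula give
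\[
Z^{\times(N_1+N_2)}=f_\ast\bigl(\mathrm{pr}_1^\ast y\cdot\mathrm{pr}_2^\ast(f^\ast Z)^{\times N_2}\bigr)=0.\qedhere
\]
\end{proof}

Now fix $g\geq1$. For a set $P$ of at least two markings, let $D_P$ be the \emph{tail divisor}, on which the markings in $P$ lie on a genus zero side of a separating node. It is the image of
\[
\iota_P\colon\Mb_{g,P^c\sqcup\ast}\times\Mb_{0,P\sqcup\ast}\to\Mb_{g,n}.
\]
We call the other boundary divisors \emph{genus lowering}, since their gluing maps involve only genera less than $g$. The complement of their union is the space $\M^{\rt}_{g,n}$ of curves with rational tails.

For distinct markings $i$ and $j$, put $\Delta_{i,j}=\sum_{P\ni i,j}D_P$. This is the pullback of $D_{\{i,j\}}$ under the map which forgets all other markings. For $n\geq2$ define
\begin{equation}\label{theta}
\Theta_N=\prod_{l=1}^N\bigl(\Delta_{1,n+l}-\Delta_{2,n+l}\bigr)\in\CH^N(\Mb_{g,n+N})_\Q.
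\end{equation}

\begin{lemma}\label{relation}
For $N$ sufficiently large, $\Theta_N$ is a sum of classes pushed forward along the gluing maps of genus lowering divisors.
\end{lemma}

\begin{proof}
The stack $B=\M^{\rt}_{g,2}$ parametrizes smooth curves of genus $g$ with two points which may coincide. Let $\C\to B$ be its universal smooth curve, with its two sections. Contracting rational tails defines a map $\M^{\rt}_{g,n+N}\to\C_B^N$, which remembers the images of the markings $1,2,n+1,\dots,n+N$. Under this map, $Z^{\times N}$ pulls back to the restriction of $\Theta_N$.

The stack $B$ has a proper, generically finite cover by a smooth variety. Pullback along such a cover is injective on rational Chow groups, so Lemma \ref{nilp} applies to $B$. Thus $\Theta_N$ vanishes on $\M^{\rt}_{g,n+N}$ for large $N$. The claim follows from the localization sequence, because the gluing maps are proper and together surject onto the complement.
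\end{proof}

\begin{remark}
In cohomology the vanishing of $Z^{\times N}$ is elementary. It is a product of $N$ classes which restrict to zero on the fibers of $\C^N_B\to B$. So it lies in the $N$-th step of the Leray filtration, which is zero for $N>2\dim B$.
\end{remark}

\subsection{Positive genus}

For a tuple $v$, write $v^P=\prod_{i\in P}v_i$.

\begin{lemma}\label{tails}
Fix $g\geq1$. Let $\omega_n\colon V^{\otimes n}\to A^\ast(\Mb_{g,n})\otimes\Lambda$ be $S_n$-equivariant linear maps, for $n\geq1$. Suppose that for every mixed tuple $v$:
\begin{enumerate}
\item[(a)] $\omega(v)$ pulls back to zero along the gluing map of each genus lowering divisor;
\item[(b)] $\iota_P^\ast\,\omega(v)=\omega(v_{P^c},v^P)\times1$ for each tail divisor $D_P$.
\end{enumerate}
Then $\omega(v)=0$ for every mixed tuple $v$.
\end{lemma}

\begin{proof}
Let $w=(w_1,\dots,w_t)$ be a mixed tuple, and let $\pi\colon\Mb_{g,t+1}\to\Mb_{g,t}$ forget the last marking. We claim that
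\begin{equation}\label{collide}
\pi_\ast\bigl(\omega_{t+1}(w,e)\cdot\Delta_{i,t+1}\bigr)=\omega_t(w_1,\dots,ew_i,\dots,w_t).
\end{equation}
Consider the terms $D_P$ of $\Delta_{i,t+1}$. The divisor with $P=\{i,t+1\}$ is a section of $\pi$, and by (b) it contributes the right-hand side.

If $|P|\geq3$, then on the source of $\iota_P$ the map $\pi$ forgets a point of the genus zero factor, and has one-dimensional fibers in that factor. By (b), our class is pulled back from the other factor. Its pushforward is therefore zero. This proves (\ref{collide}).

Now let $v$ be a mixed tuple of length $n$. By equivariance we may assume $v_1\in V'$ and $v_2\in V''$. Then $ev_1=v_1$ and $ev_2=0$, so (\ref{collide}) gives
\[
\pi_\ast\Bigl(\omega_{n+l}(v,e,\dots,e)\cdot(\Delta_{1,n+l}-\Delta_{2,n+l})\Bigr)=\omega_{n+l-1}(v,e,\dots,e)
\]
for every $l\geq1$. The factors of (\ref{theta}) with index less than $l$ are pulled back under the map which forgets the marking $n+l$. Forgetting the last $N$ markings one at a time and using the projection formula, we obtain
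\[
\omega_n(v)=\pi_\ast\bigl(\omega_{n+N}(v,e,\dots,e)\cdot\Theta_N\bigr).
\]
For $N$ large, the product on the right is zero by Lemma \ref{relation}, hypothesis (a) and the projection formula.
\end{proof}

\begin{corollary}\label{criterion}
A CohFT which is split in genus zero is split.
\end{corollary}

\begin{proof}
Suppose not. Let $d>0$ be the least degree in which there is a nonzero mixed class, and define $\omega$ as in Lemma \ref{linear}. Let $g\geq1$ be the least genus in which $\omega$ is nonzero.

Since $\omega$ vanishes in lower genus, Lemma \ref{linear} gives condition (a) of Lemma \ref{tails}. On a tail divisor, the term with $\omega$ on the genus zero factor vanishes. The other term is
\[
\sum_\alpha\omega(v_{P^c},b_\alpha)\times\eta(b^\alpha,v^P)=\omega(v_{P^c},v^P)\times 1.
\]
This is condition (b). Hence $\omega$ vanishes in genus $g$, a contradiction.
\end{proof}

\subsection{Massey products}\label{sec:massey}

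We recall the following from \cite[Sections 1 and 3.1]{Ward}. The Feynman transform of $H_\ast(\Mb)$ is bigraded by the number of edges $r$ and the cohomological degree $s$ of the vertex labels. Its homology in bidegree $(r,s)$ is $\gr^W_sH_c^{r+s}(\M_{g,n})$. Homotopy transfer \cite{WardMP} produces Massey products $\mu_\gamma$ on this homology, and their duals give the differential of the minimal model.

We choose the transfer data to be homogeneous for the bigrading. Then each $\mu_\gamma$ preserves the total value of $s$ and raises the total value of $r$ by one, and the minimal model is a resolution graded by $r$. In particular $H_\ast(\Mb)=\mathbb F/I$. Here $\mathbb F$ is the free modular operad on the duals of the classes with $r=0$. The ideal $I$ is generated by the elements $\sum_\gamma\mu_\gamma^\ast(\rho)$, where $\rho$ runs over the duals of the classes with $r=1$.

\begin{proof}[Proof of Theorem \ref{massey}]
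Let $V=\Q^n$, with an orthonormal basis of orthogonal idempotents $e_1,\dots,e_n$. Let $\Omega^0$ be the corresponding degree zero theory, viewed as a map from $\mathbb F$ to the endomorphism modular operad of $V$.

We define a derivation $\omega$ along this map by giving its values on generators. For a generator $\beta$ of type $(g,n)$, put $\omega(\beta)(e_1,\dots,e_n)=\langle u,\beta\rangle$. Extend this equivariantly to the permutations of $(e_1,\dots,e_n)$, and by zero to other tuples of basis vectors. Let $\omega$ vanish on generators of all other types.

Then $\omega$ vanishes in genus less than $g$. In genus $g$ it can be nonzero only on trees with one vertex of type $(g,n)$, whose other vertices carry genus zero generators of degree zero. The only such generator has type $(0,3)$.

Suppose that all the products $\mu_\gamma(u,1,\dots,1)$ vanish. Then $\omega$ kills the generators of $I$ in genus at most $g$. Since $\Omega^0$ kills $I$, the derivation $\omega$ kills all of $I$ in this range. It therefore defines classes $\omega_t(v)\in H^s(\Mb_{g,t})$.

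The derivation rule says that these classes satisfy conditions (a) and (b) of Lemma \ref{tails}, for $e=e_1$. The tuple $(e_1,\dots,e_n)$ is mixed because $n\geq2$. So $\omega_n(e_1,\dots,e_n)=0$, which contradicts $u\neq0$.
\end{proof}

\section{Construction of the decomposition}

In this section we construct $R$, prove its uniqueness and identify it for homogeneous theories. Lemmas \ref{exist} and \ref{unique} use only the properties in Lemma \ref{action}, so they hold for both actions.

\subsection{Existence}

\begin{lemma}\label{exist}
For every genus zero theory $\Omega$ and every even idempotent $e$, there is $R\in G(V)$ such that $R^{-1}\Omega$ is split.
\end{lemma}

\begin{proof}
We construct theories $\Omega_{(k)}$ whose mixed classes vanish in degrees less than $k$, starting from $\Omega_{(1)}=\Omega$. Given $\Omega_{(k)}$, define $r_k\colon V''\to V'$ by
\[
\eta(a,r_kc)=\tau_k(\Omega_{(k)};a,c).
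\]
Extend it to an endomorphism exchanging $V'$ and $V''$ by requiring $r_k^\ast=(-1)^{k+1}r_k$. Then $\exp(r_kz^k)$ lies in $G(V)$, and we put $\Omega_{(k+1)}=\exp(r_kz^k)\,\Omega_{(k)}$.

By Lemma \ref{action}(2), this leaves degrees less than $k$ unchanged and makes $\tau_k$ vanish. By Lemma \ref{genus0}, the mixed classes of $\Omega_{(k+1)}$ vanish in degree $k$ as well.

The product $\cdots\exp(r_2z^2)\exp(r_1z)$ converges $z$-adically. We take it to be $R^{-1}$. Then $R^{-1}\Omega$ agrees with $\Omega_{(k)}$ in degrees less than $k$ for every $k$, so it is split.
\end{proof}

\subsection{Uniqueness}

\begin{lemma}\label{unique}
If $\Phi$ and $R\Phi$ are both split in genus zero, then $R$ is diagonal.
\end{lemma}

\begin{proof}
Suppose that $rz^k$ is the lowest nonzero term of the off-diagonal part of $R$. Let $Q\in G(V)$ be the exponential of the diagonal part of $\log R$. Then $RQ^{-1}=1+rz^k+O(z^{k+1})$, and this element carries the split theory $Q\Phi$ to the split theory $R\Phi$. Lemma \ref{action}(2) gives $\eta(a,rc)=0$ for all $a\in V'$ and $c\in V''$. Since $r^\ast=(-1)^{k+1}r$, it follows that $r=0$, a contradiction.
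\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $V_1,\dots,V_{m-1}$ have units $e_1,\dots,e_{m-1}$. A theory is a direct sum along $V_1\times\dots\times V_m$ exactly when it is split for each $e_i$. So part (3) is Corollary \ref{criterion}, and part (2) follows from Lemma \ref{unique} and Lemma \ref{action}(1).

For part (1), apply Lemma \ref{exist} to $e_1$, then to $e_2$ in the summand $V_2\times\dots\times V_m$, and so on. By Lemma \ref{action}(1), each step preserves the earlier splittings. This gives $R$ such that $R^{-1}\Omega$ is a direct sum in genus zero. By part (3) it is a direct sum in all genera.

With the unit-preserving action, $R^{-1}\cdot\Omega$ has a flat unit, and hence so do its summands.
\end{proof}

\begin{proof}[Proof of Corollary \ref{classification}]
A finite-dimensional graded commutative unital algebra is a product of local algebras. For (1), apply Theorem \ref{main} to this product, and then apply Theorem \ref{teleman} to the sum of the one-dimensional summands.

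For (2), choose $R$ decomposing the given genus zero theory, as in the preceding proof. By Theorem \ref{main}(3), the map $\Omega\mapsto R^{-1}\cdot\Omega$ carries its extensions bijectively to direct sums of extensions of the summands.
\end{proof}

\subsection{Homogeneous theories}\label{sec:hom}

Fix an even skew-adjoint $\mu\in\End(V)$, an even vector $E\in V$ and a scalar $\delta$. Let $\deg$ be the operator which multiplies a class of degree $d$ by $d$. Define
\[
(\mathsf H\Omega)_{g,n}(v)=\Bigl(\deg-\delta\bigl(g-1+\tfrac n2\bigr)\Bigr)\Omega_{g,n}(v)-\sum_{i}\Omega_{g,n}(\dots,\mu v_i,\dots)+\pi_\ast\Omega_{g,n+1}(v,E).
\]
The theory is \emph{homogeneous} if $\mathsf H\Omega=0$. We write $\xi$ for multiplication by $E$, which is self-adjoint.

The next calculation is the one which determines $R$ in the semisimple case \cite[Section 8]{Tel}. We include it to show that it does not require semisimplicity.

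\begin{lemma}\label{variation}
Let $\Phi$ be a CohFT, let $\Omega=R\Phi$, and put $S=R^{-1}$. Let $\epsilon^2=0$. Then $\Omega+\epsilon\,\mathsf H\Omega=R_\epsilon(\Phi+\epsilon\Psi)$, where $R_\epsilon^{-1}=S+\epsilon\dot S$ and
\begin{align*}
\dot S&=z\partial_zS-S\mu+[\xi,S]/z,\\
\Psi_{g,n}(v)&=\Bigl(\deg-\delta\bigl(g-1+\tfrac n2\bigr)\Bigr)\Phi_{g,n}(v)+\pi_\ast\Phi_{g,n+1}\bigl(v,S(\psi_{n+1})E\bigr).
\end{align*}
\end{lemma}

\begin{proof}
We apply each term of $\mathsf H$ to the graph sum. Varying $S$ by $\dot S$ varies the edge term $\Ed$ by
\begin{equation}\label{edgevar}
-\frac{\dot S(x)S^\ast(y)+S(x)\dot S^\ast(y)}{x+y}.
\end{equation}

The number $g-1+n/2$ is additive over the vertices of a graph. The operator $\deg$ acts by $\deg$ at vertices, by $z\partial_z$ at legs and by $1+x\partial_x+y\partial_y$ at edges. Its effect at an edge is (\ref{edgevar}) for $\dot S=z\partial_zS$. The term involving $\mu$ varies the legs by $-S\mu$, and for this variation (\ref{edgevar}) is zero because $\mu$ is skew.

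It remains to push forward the graph sum for $\Omega_{g,n+1}(v,E)$. After stabilization, the last marking lies at a vertex, on a leg, or on an edge. In the first case we use, for each half edge $h$ at that vertex and each series $f$,
\[
f(\psi_h)=\pi^\ast f(\psi_h)+D_{\{h,n+1\}}\cdot\pi^\ast\frac{f(\psi_h)-f(0)}{\psi_h}.
\]
The pulled-back terms give the last term of $\Psi$. The divisors $D_{\{h,n+1\}}$ are disjoint, and on each of them the class $\Phi$ restricts with a factor $\xi$ inserted at $h$. We combine these divisor terms with the graphs in which the last marking lies on a trivalent genus zero vertex.

At a leg, the total is
\[
\xi\,\frac{S(z)-1}{z}+\Ed(z,0)\,\xi=\frac{[\xi,S(z)]}z.
\]
At an edge, the total is
\[
\xi\,\frac{\Ed(x,y)-\Ed(0,y)}x+\frac{\Ed(x,y)-\Ed(x,0)}y\,\xi+\Ed(x,0)\,\xi\,\Ed(0,y)
=\frac{\xi\Ed}{x}+\frac{\Ed\xi}{y}+\frac{S(x)\xi S^\ast(y)-\xi}{xy}.
\]
Multiplying by $x+y$ shows that this equals (\ref{edgevar}) for $\dot S=[\xi,S]/z$.
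\end{proof}

\begin{proof}[Proof of Theorem \ref{homog}]
Write $\Omega=R\Phi$ with $\Phi$ a direct sum. This covers the unit-preserving action too, since translation preserves direct sums. Put $b=\dot SR\in\End(V)[[z]]$. Then $b(z)+b^\ast(-z)=0$ and $R_\epsilon=R(1-\epsilon b)$, and a direct computation gives
\[
R^{-1}\nabla R=z\partial_z+\xi/z-b.
\]
Since $\xi$ is block diagonal, we must show that $b$ is diagonal for each idempotent $e=e_i$.

Because $\mathsf H\Omega=0$, Lemma \ref{variation} gives
\[
(1-\epsilon b)(\Phi+\epsilon\Psi)=\Phi.
\]
Both $\Phi$ and $\Psi$ vanish on mixed tuples, and so does the variation of $\Phi$ by the diagonal part of $b$. Hence the variation of $\Phi$ by the off-diagonal part of $b$ also vanishes on mixed tuples.

Suppose this off-diagonal part has lowest nonzero term $b_kz^k$, with $k\geq0$. The calculation in Lemma \ref{action}(2), which applies to first-order variations for $k=0$ as well, shows that it changes $\tau_k(\Phi;a,c)$ by $\epsilon\,\eta(a,b_kc)$. Since $b_k^\ast=\pm b_k$, we get $b_k=0$, a contradiction.

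For the converse, let $R_0$ be given by Theorem \ref{main}, and suppose $R^{-1}\nabla R$ is block diagonal. Then $Q=R_0^{-1}R$ satisfies
\[
z\partial_zQ+[\xi,Q]/z=Q\,B-B_0\,Q
\]
for block diagonal power series $B$ and $B_0$. The off-diagonal part of $Q$ satisfies the same equation. Its lowest coefficient therefore commutes with $\xi$, and is zero by hypothesis. So $Q$ is block diagonal, and $R=R_0Q$ decomposes $\Omega$ by Lemma \ref{action}(1).
\end{proof}

\begin{example}\label{gw}
Let $X$ be a smooth complex projective variety, and let $\Lambda$ be an algebraically closed field containing its Novikov ring. The Gromov--Witten classes of $X$ form a CohFT with flat unit on $V=H^\ast(X;\Lambda)$. By the dimension and divisor axioms it is homogeneous, with $E=c_1(X)$, $\delta=\dim X$, and $\mu$ acting on $H^p(X)$ by $(p-\dim X)/2$.

The generalized eigenspaces $V_\lambda$ of $\xi=c_1(X)\star$ are factors of the quantum cohomology ring, and they satisfy the hypothesis in the second half of Theorem \ref{homog}. We conclude that in all genera
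\[
\Omega^X=R\cdot\bigoplus_\lambda\Phi_\lambda.
\]
Here $\Phi_\lambda$ is a CohFT with flat unit on $V_\lambda$, and $R$ is any element of $G(V)$ which block diagonalizes $z\partial_z+\mu+\xi/z$. In particular $R$ may be computed from the grading and the matrix of $c_1(X)\star$ alone.
\end{example}

\end{document}
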